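\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\sR}{\mathscr R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\numberwithin{equation}{section}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{Th}{Theorem}[section]
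\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[Th]{Definition}
\newtheorem{rem}[Th]{Remark}

\begin{document}
\title[Hecke $L$-values modulo $p$ in almost all Galois orbits]{Non-vanishing modulo $p$ of Hecke $L$-values in almost all Galois orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field, $p\ge5$ a prime split in $K$, and $\Psi$ a Hecke character of infinity type $(k,j)$ with $0\le -j<k$, unramified above $p$. Order all finite-order Hecke characters $\chi$ unramified above $p$ by conductor, with no other restriction on their ramification. We show that $100\%$ of them have a Galois conjugate $\chi^\sigma$ for which the algebraic part of $L(\overline{\Psi\chi^\sigma},k+j)$ is a $p$-adic unit. This also holds for inert $p$ if $j=0$ and $k\le p$. We prove the corresponding statement for eigenspaces of $p$-class groups, for both split and inert $p$. When the conductor is dominated by a power of a fixed split prime, every conjugate has these properties.
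\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $p$. One expects that twisting a critical $L$-value by a character of large order usually produces a $p$-adic unit. L.~Washington \cite{Was} proved this for Dirichlet $L$-values along the cyclotomic $\ZZ_q$-extension, $q\neq p$, and deduced that $p$-class numbers are bounded in that tower. E.~Friedman \cite{Fri} allowed finitely many primes $q$, and W.~Sinnott \cite{Sin} gave a proof based on rational functions in characteristic $p$.

Over an imaginary quadratic field $K$, J.~Lamplugh \cite{Lam} treated the $\ZZ_q$-extension ramified at one split prime, assuming class number one. T.~Tanaka \cite{Tan} recently extended his theorem to all critical infinity types. Anticyclotomic towers are the subject of work of H.~Hida \cite{Hid}, T.~Finis \cite{Fin}, M.-L.~Hsieh \cite{Hsi}, W.~He \cite{He} and Burungale--He--Kobayashi--Ota \cite{BHKO}. For the $\ZZ_q^2$-extension, the main result of D.~Kundu and A.~Lei \cite{KL} is that the $p$-adic valuation is constant on a Zariski dense set of characters. They expect a similar generic vanishing for $p$-class groups.

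All of these results fix the set of ramified primes, so they concern a set of characters of density zero. Much less is known when the ramification varies. For Dirichlet characters of large modulus $N$, A.~Burungale and H.-S.~Sun \cite{BS} obtain about $N^{1/2}$ non-vanishing values modulo $p$. Here we prove a statement of density one in the family of \emph{all} finite-order Hecke characters of $K$.

Throughout, $p\ge5$ is unramified in $K$. We fix embeddings of $\overline\QQ$ in $\CC$ and in $\CC_p$. Let $\Psi$ be a Hecke character of infinity type $(k,j)$, where $0\le -j<k$, with conductor prime to $p$. We assume that
\begin{equation}\label{hyp}
\text{either $p$ splits in $K$, or $j=0$ and $k\le p$.}
\end{equation}
For a character $\epsilon$ of this infinity type, put
\[
\Lalg(\overline\epsilon)=\frac{(k-1)!\,L(\overline\epsilon,k+j)}{(2\pi)^j\,\Omega_\infty^{k-j}},
\]
where $L$ is the primitive $L$-function and $\Omega_\infty$ is the period chosen in \S\ref{S:basic}. This is $(k-1)!$ times the quantity considered in \cite{KL}.

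For a finite-order character $\chi$, let $\widetilde\chi$ be its reduction, with values in $\overline\FF_p^\times$, and let $F/K$ be the cyclic extension cut out by $\widetilde\chi$. Write $A(\chi)$ for the $\widetilde\chi$-eigenspace of $\mathrm{Cl}(F)\otimes\overline\FF_p$.

We measure density by ordering characters by the norm of their conductor. There are $\asymp X^2$ characters with conductor of norm at most $X$, and a positive proportion of them are unramified above $p$.

\begin{lthm}\label{thmA}
There is a set $\mathcal T$ of finite-order Hecke characters of $K$, of density one and depending only on $K$, with the following property. Let $p$ and $\Psi$ be as above and let $m\ge1$. For all but finitely many $\chi\in\mathcal T$ that are unramified above $p$, there exist $\sigma,\sigma'\in\Gal(\overline\QQ/\QQ(\mu_m))$ such that
\[
\ord_p\Lalg\big(\overline{\Psi\chi^\sigma}\big)=0\qquad\text{and}\qquad A(\chi^{\sigma'})=0 .
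\]
\end{lthm}

No conjugation is needed when one split prime dominates the conductor.

\begin{lthm}\label{thmB}
Let $q\ne p$ be an odd prime with $q\cO_K=\fq\fq^*$, $\fq\ne\fq^*$. There is a constant $C=C(K,p,q,\Psi)$ such that
\[
\ord_p\Lalg\big(\overline{\Psi\chi}\big)=0\qquad\text{and}\qquad A(\chi)=0
\]
for every finite-order $\chi$ of conductor $\fq^n\fg$, where $\fg$ is prime to $p\fq$ and $n\ge C\log(2N\fg)$.
\end{lthm}

\begin{rem}
Moving $\chi$ in its orbit amounts to moving the prime above $p$. For example, let $\Psi$ come from a CM elliptic curve over $K$ and let $\mathfrak p\mid p$ be a prime of $K$. Theorem~\ref{thmA} then says that $L(\overline{\Psi\chi},1)/\Omega_\infty$ is a unit at some prime above $\fp$, for $100\%$ of the $\chi$ unramified above $p$. In particular it is not divisible by $\fp$. This is an analogue, for varying ramification, of the vanishing of a $\mu$-invariant. The curve may be ordinary or supersingular at $\fp$.
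\end{rem}

\subsection*{Outline of proofs}
Both theorems come from a single criterion, Theorem~\ref{thm:Gamma}. There are four steps.
\begin{enumerate}[(1)]
\item We prove that translates of a function on a ray class group, given by values of rational functions at torsion points, are linearly independent modulo $p$ (\S\S\ref{S:functions}--\ref{S:indep}).
\item We show that if the Gamma transform of such a function vanishes on the Galois orbit of a character with small kernel, then a small number of its translates are linearly dependent (\S\ref{S:Gamma}).
\item We express $L$-values and logarithms of elliptic units as Gamma transforms (\S\ref{S:A}).
\item We show that for almost all characters the relation in (2) is short enough for (1) to exclude it (Appendix~\ref{S:app}).
\end{enumerate}
Step (1) builds on Lamplugh's combination of simultaneous Diophantine approximation with a count of zeros, which is also used in \cite[\S4]{KL}. Applied to the whole conductor $\ff$, that argument handles at most about $\log N\ff$ translates, and the relation in (2) typically has far more. We instead vary the torsion point at one prime factor of $\ff$ and freeze its other components. The remaining part of the conductor then contributes only through the \emph{number} of translates. The independence statement holds for an arbitrary set of translates, with no Diophantine hypothesis.

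Step (2) extends Washington's use of traces to characters of arbitrary order. In characteristic zero, large Galois orbits were exploited by D.~Rohrlich \cite{Roh} and G.~Chinta \cite{Chi}. An early use of a full orbit modulo $2$ is D.~Estes's theorem \cite{Est} on cyclotomic fields of conductor $2q+1$. Step (4) uses methods familiar from the study of Carmichael's function \cite{EPS}.

\begin{rem}
Taking $\fg={\fq^*}^{n'}$ in Theorem~\ref{thmB} covers every character of the $\ZZ_q^2$-extension in a cone $n\ge C'(n'+1)$. These characters are Zariski dense, because their closure contains infinitely many cosets of a one-dimensional torus. We thus obtain the Zariski density statement of \cite{KL} with an explicit valuation, with no hypothesis on class numbers or on the principality of $\fq$, and together with the class group statement expected there.

Tanaka \cite{Tan} points out that for $j<0$ the rationality of the function used in \cite{KL} needs a separate argument. We treat $j<0$ by a congruence with $j=0$.
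\end{rem}

Two natural problems are not solved here.
\begin{itemize}
\item Theorem~\ref{thmA} provides a good conjugate in almost every orbit. We do not prove that most conjugates are good. See Remark~\ref{rem:GRH} for a conditional count.
\item Theorem~\ref{thmB} says nothing when $n$ and $n'$ are close. In particular, it does not reach the cyclotomic $\ZZ_q$-extension of $K$.
\end{itemize}

\section{Basic notions}\label{S:basic}

Write $\cO=\cO_K$, let $h$ be the class number, and let $w=|\mu_K|$. The embedding in $\CC_p$ determines a prime $\fP$ of $\overline\QQ$, with residue field $\FF=\overline\FF_p$, lying over a prime $\fp$ of $K$. The words \emph{integral} and \emph{unit}, applied to numbers, refer to $\fP$. The ray class group and ray class field modulo $\fm$ are $G_\fm$ and $\sR(\fm)$.

A Hecke character of infinity type $(k,j)$ and modulus $\fm$ satisfies $\epsilon((\alpha))=\alpha^k\overline\alpha^j$ for $\alpha\equiv1\bmod^*\fm$. Thus $L(\overline\epsilon,k+j)=L(\epsilon^{-1},0)$. We write $\cL_\fm(\epsilon)$ for $\Lalg(\overline\epsilon)$ with the Euler factors at primes dividing $\fm$ removed.

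There is an elliptic curve with complex multiplication by $\cO$ and good reduction above $p$, defined over a number field $M\supset K$ unramified above $p$; see \cite[II.1]{dS}. We may therefore choose $\Omega_\infty$ so that
\[
y^2=4x^3-g_2(\Omega_\infty L)\,x-g_3(\Omega_\infty L)
\]
has integral coefficients in $M$ and unit discriminant when $L=\cO$. This determines $\Omega_\infty$ up to a unit. Isogenies of degree prime to $p$ are \'etale, so the same properties hold for every fractional ideal $L$ prime to $p$.

Fix representatives $L_1,\dots,L_h$ of the ideal classes, prime to $p$. Let $\cE_i$ be the resulting curves over the ring of integers $W$ of $M_\fP$, and let $E_i$ be their reductions. For $v\in K/L_i$, let $\widetilde v\in E_i(\FF)$ be the reduction of the torsion point with parameter $\Omega_\infty v$. We use the following standard facts.
\begin{enumerate}[(E1)]
\item The map $v\mapsto\widetilde v$ is $\cO$-linear and surjective. Its kernel is the $\fp$-primary part of $K/L_i$.
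\item Let $\beta\in K^\times$ satisfy $\beta L_i\subset L_{i'}$, and put $\fa=\beta L_iL_{i'}^{-1}$. Then $\beta$ induces an isogeny $E_i\to E_{i'}$, compatible with (E1), of degree $N\fa$ and inseparable degree $N\fp^{\ord_\fp\fa}$.
\item There are a power $Q$ of $p$ and a generator $\varpi$ of a power of $\fp$ such that every $E_i$ is defined over $\FF_Q$ and has $Q$-power Frobenius $\varpi$.
\end{enumerate}
We may replace $(Q,\varpi)$ by $(Q^b,\varpi^b)$ for any $b\ge1$.

\section{Elliptic functions on ray class groups}\label{S:functions}

Let $\fm\ne\cO$ be an integral ideal prime to $\fp$. Let $P_\fm$ be the set of pairs $(i,v)$ in which $v\in K/L_i$ has annihilator exactly $\fm$. If $\alpha\in K$ represents $v$, then $\alpha\fm L_i^{-1}$ is an integral ideal prime to $\fm$. Two representatives have ratio $\equiv1\bmod^*\fm$, so the class
\[
[i,v]=[\alpha\fm L_i^{-1}]\in G_\fm
\]
is well defined. The map $P_\fm\to G_\fm$ is surjective, and its fibres are the $\mu_K$-orbits. They all have the same size, which divides $w$. For $t\in\cO$ prime to $\fm$ we have $[i,tv]=(t)\cdot[i,v]$.

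\begin{Defi}\label{def:ell}
Let $\fc\mid\fm$, let $a\ge2$ be an integer prime to $p\fm$, and let $e\ge1$. A map $\Theta:G_\fm\to\FF$ is an \emph{elliptic function of type $(\fc,a,e)$} if
\[
\Theta([i,v])=\lambda(i,v)\,R_i(\widetilde v)\qquad\text{for all }(i,v)\in P_\fm,
\]
where:
\begin{enumerate}[(i)]
\item $R_i\in\FF(E_i)$ is regular outside $E_i[a]$, has a pole of order exactly $e$ at each non-zero point of $E_i[a]$, and has a pole of order at most $e$ at the origin;
\item $\lambda:P_\fm\to\FF^\times$ satisfies $\lambda(i,tv)=\lambda(i,v)$ whenever $t$ is prime to $\fm$ and $t\equiv1\bmod\fc$.
\end{enumerate}
It is \emph{defined over $\FF_Q$} if $R_i\in\FF_Q(E_i)$, the values of $\lambda$ lie in $\FF_Q$, and $\varpi\equiv1\bmod\fc$. Its \emph{Gamma transform} at a character $\kappa:G_\fm\to\FF^\times$ is
\[
\Gamma_\Theta(\kappa)=\sum_{x\in G_\fm}\kappa(x)^{-1}\Theta(x).
\]
\end{Defi}

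\begin{Lemma}\label{lem:Frob}
If $\Theta$ is defined over $\FF_Q$, then $\Gamma_\Theta(\kappa)=0$ if and only if $\Gamma_\Theta(\kappa^Q)=0$.
\end{Lemma}

\begin{proof}
By (E3), $\Theta(x)^Q=\Theta((\varpi)x)$. Hence $\Gamma_\Theta(\kappa)^Q=\kappa((\varpi))^Q\,\Gamma_\Theta(\kappa^Q)$.
\end{proof}

\section{Linear independence results}\label{S:indep}

Fix an elliptic function $\Theta$ of type $(\fc,a,e)$ on $G_\fm$. Call a divisor $\fn$ of $\fm$ \emph{admissible} if, with $\fd=\fm\fn^{-1}$, the following hold: $\fc\mid\fd$; the ideal $\fn$ is a positive power of a prime $\fq$; and either $\fq\mid\fd$ or $\fn=\fq$.

\begin{Th}\label{thm:indep}
There is a constant $c_K\ge1$, depending only on $K$, with the following property. Let $\fn$ be admissible, and let $B\subset G_\fm$ be a subset whose image in $G_\fn$ has at most $\rho$ elements. If
\[
N\fn>\big(c_K\,e\,a^2\,|B|\big)^{\rho},
\]
then the functions $x\mapsto\Theta(bx)$, for $b\in B$, are linearly independent over $\FF$.
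\end{Th}

The norm of $\fd$ does not occur in the hypothesis.

\begin{proof}
Suppose that $\sum_b c_b\Theta(bx)=0$ for all $x$. Shrinking $B$, we may assume that it is non-empty and that every $c_b$ is non-zero. Write $b=[i(b),v_b]$, and abbreviate $L_{i(b)},E_{i(b)},R_{i(b)}$ to $L_b,E_b,R_b$.

\emph{Step 1: varying the point at $\fq$ only.}
Choose $\gamma\in\cO$ with $\gamma\cO+\fm=\fd$. If $\fq\mid\fd$, put $\tau=1$. If $\fq\nmid\fd$, take $\gamma\equiv1\bmod\fq$ and put $\tau=1-\gamma$. Set
\[
x_b=\gamma v_b,\qquad y_b=\tau v_b.
\]
Each $x_b$ has annihilator $\fn$. All the $y_b$ have the same annihilator $\fd'$, which is $\fm$ in the first case and $\fd$ in the second.

For $t\in\cO\setminus\fn$, the element $\tau+t\gamma$ is prime to $\fm$ and congruent to $1$ modulo $\fc$. Evaluate the relation at $x=(\tau+t\gamma)$, and absorb $\lambda(i(b),v_b)$ into $c_b$. This gives
\begin{equation}\label{eq:rel}
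\sum_{b\in B}c_bR_b(\widetilde y_b+t\widetilde x_b)=0\qquad(t\in\cO\setminus\fn).
\end{equation}
The arguments have annihilator $\fm$, so none of them is a pole.

Suppose that $b$ and $b'$ have the same image in $G_\fn$. Then $i(b)=i(b')$, and representatives of $v_b$ and $v_{b'}$ satisfy $\alpha'/\alpha\equiv\zeta\bmod^*\fn$ for some $\zeta\in\mu_K$. It follows that $x_{b'}=\zeta x_b$. So the pairs $(i(b),x_b)$ lie in at most $\rho$ orbits of $\mu_K$.

\emph{Step 2: approximation.}
Put $T=ea^2|B|$. Subdivide a fundamental parallelogram of $L_i$ into at most $c_KT$ cells, each of squared diameter less than $NL_i/(2T)$. By homothety, $c_K$ depends only on $K$.

Take one $b$ from each of the orbits above. To each $u\in\cO/\fn$ attach the list of cells containing the points $ux_b$. By hypothesis, two residues have the same list. Let $u\in\cO\setminus\fn$ be their difference. Then for every $b\in B$, the class $ux_b$ has a representative $\delta_b\in K^\times$ with
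\[
|\delta_b|^2<NL_b/(2T).
\]

Let $\fn'=\{t\in\cO:tu\in\fn\}$. This proper ideal is the annihilator of every $ux_b$. Write $\fn'=\nu L_0$, where $L_0$ is one of the $L_i$, and let $E_0$ be the corresponding curve. Then $\beta_b=\nu\delta_b$ defines an isogeny $E_0\to E_b$. Its ideal $\fa_b=\delta_b\fn'L_b^{-1}$ satisfies $N\fa_b<N\fn'/(2T)$. The rational function
\[
S(z)=\sum_{b\in B}c_bR_b(\widetilde y_b+\beta_bz)\in\FF(E_0)
\]
therefore has degree at most
\[
\sum_b ea^2N\fa_b<N\fn'/2\le N\fn'-1.
\]
For $t\in\cO\setminus\fn'$ we have $\beta_b(t/\nu)=tux_b$ and $tu\notin\fn$. By \eqref{eq:rel}, $S$ vanishes at the reduction of $t/\nu\in K/L_0$. By (E1), this gives $N\fn'-1$ distinct zeros. Hence $S=0$.

\emph{Step 3: a pole that cannot cancel.}
Choose $b$ with $N\fa_b$ maximal. Write $\fa^\circ$ for the prime-to-$\fp$ part of an ideal $\fa$.

Let $t_0\in K/L_b$ have annihilator $a\cO$. Then $t_0-y_b$ has annihilator $\fh=a\fd'$. By the Chinese remainder theorem, it has a representative $\eta$ such that the integral ideal $\eta\fh L_b^{-1}$ is prime to $\fh\fa_b$. Then $\eta/\beta_b\in K/L_0$ has annihilator $\fh\fa_b$, and its reduction $z_0$ has annihilator $\fh\fa_b^\circ$. By (E2), the $b$-th summand of $S$ has a pole at $z_0$ of order exactly $e\,N\fp^{\ord_\fp\fa_b}$.

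Since $S=0$, some summand with $b'\ne b$ has a pole of at least this order at $z_0$. Comparing orders gives $\ord_\fp\fa_{b'}\ge\ord_\fp\fa_b$. Moreover $\widetilde y_{b'}+\beta_{b'}z_0\in E_{b'}[a]$, so $\fh$ kills $\beta_{b'}z_0$. Thus $\fh\fa_{b'}^\circ$ kills $z_0$, and $\fa_b^\circ\mid\fa_{b'}^\circ$. We conclude that $\fa_b\mid\fa_{b'}$, and maximality forces $\fa_b=\fa_{b'}$.

Consequently $i(b)=i(b')$ and $\delta_{b'}=\zeta\delta_b$ for some $\zeta\in\mu_K$. Both $\widetilde y_{b'}+\zeta\beta_bz_0$ and $\zeta(\widetilde y_b+\beta_bz_0)$ are $a$-torsion. Since $a$ is prime to $\fm$, we get $y_{b'}=\zeta y_b$.

If $\fq\mid\fd$, this says that $v_{b'}=\zeta v_b$. Otherwise $u$ is invertible modulo $\fn=\fq$, so also $x_{b'}=\zeta x_b$. Adding the two equalities gives $v_{b'}=\zeta v_b$ again. In both cases $b'=b$, a contradiction.
\end{proof}

\section{A theorem on Gamma transforms in Galois orbits}\label{S:Gamma}

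\begin{Th}\label{thm:Gamma}
Let $\Theta$ be an elliptic function of type $(\fc,a,e)$ on $G_\fm$, and let $\fn$ be admissible. Let $\kappa:G_\fm\to\FF^\times$ have order $d$, and let $m\ge1$. Put $H=\ker\kappa^m$, and let $H_\fn$ be its image in $G_\fn$. Let $\Sigma$ be the set of primes dividing $d$ but not $m$, and let $\Sigma_\fn$ consist of those that also divide $|G_\fn|$. Set
\[
D=2^{|\Sigma|}\,|H|,\qquad \rho=2^{|\Sigma_\fn|}\,|H_\fn|.
\]
If $N\fn>(c_Kea^2D)^\rho$, then $\Gamma_\Theta(\kappa^s)\ne0$ for some integer $s\equiv1\bmod m$ prime to $pd$.
\end{Th}

\begin{proof}
Put $m'=\gcd(m,d)$, so that $H=\ker\kappa^{m'}$. Orthogonality of characters gives
\begin{equation}\label{eq:Phi}
\Phi(x):=\sum_{b\in H}\kappa(b)^{-1}\Theta(bx)
=\frac{m'}{d}\sum_{\substack{s\bmod d\\ s\equiv1\ (m')}}\Gamma_\Theta(\kappa^s)\,\kappa^s(x).
\end{equation}
Here $p\nmid d$, because $\kappa$ takes values in $\FF^\times$.

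Every invertible class in this sum has a representative that is congruent to $1$ modulo $m$ and prime to $p$. So if the conclusion fails, each non-zero term of \eqref{eq:Phi} has $s$ divisible by a prime $r\mid d$. Since $s\equiv1\bmod m'$, such a prime lies in $\Sigma$.

For $r\in\Sigma$, choose $g_r\in G_\fm$ of $r$-power order such that $\kappa(g_r)$ has order $r$. For $I\subset\Sigma$, put $g_I=\prod_{r\in I}g_r$. The function $\kappa^s$ is invariant under translation by $g_r$ when $r\mid s$. Therefore
\[
\sum_{I\subset\Sigma}(-1)^{|I|}\,\Phi(g_Ix)=0\qquad\text{for all }x\in G_\fm.
\]
The cosets $g_IH$ are distinct, since $\kappa^m(g_I)$ has order $\prod_{r\in I}r$. So this is a non-trivial relation among the translates of $\Theta$ by the $D$ elements of $B=\bigcup_Ig_IH$.

If $r\notin\Sigma_\fn$, then $g_r$ has trivial image in $G_\fn$. Hence the image of $B$ in $G_\fn$ has at most $\rho$ elements. This contradicts Theorem~\ref{thm:indep}.
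\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{S:A}

For a lattice $\Lambda$ and an odd integer $a\geq3$, let
\[
\psi_a(z,\Lambda)=\frac{\sigma(az,\Lambda)}{\sigma(z,\Lambda)^{a^2}}
=a\prod_{t}\big(\wp(z,\Lambda)-\wp(t,\Lambda)\big),
\]
where $t$ runs over the non-zero elements of $a^{-1}\Lambda/\Lambda$ modulo $\pm1$. Suppose that $p\nmid a$ and $\Lambda=\Omega_\infty L_i$. Then $\psi_a$ reduces to a function on $E_i$ with simple zeros at the non-zero $a$-torsion points, no other zeros, and a pole only at the origin.

\subsection{Gamma transforms and $L$-values}

\begin{Prop}\label{prop:L}
There exist an ideal $\fc$ prime to $\fp$, an integer $e$ and a power $Q$ of $p$, depending only on $K$, $p$ and $\Psi$, with the following property. Let $\ff\nmid\fc$ be prime to $p$, let $\fm=\lcm(\fc,\ff)$, and let $a\nmid6pN\fm$ be a prime. Then there is an elliptic function $\Theta$ of type $(\fc,a,e)$ on $G_\fm$, defined over $\FF_Q$, such that every $\chi$ of conductor $\ff$ satisfies
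\[
\Gamma_\Theta(\widetilde\chi)\ne0\ \Longrightarrow\ \ord_p\Lalg(\overline{\Psi\chi})=0 .
\]
\end{Prop}

\begin{proof}
\emph{The construction.}
Let $\varphi$ have infinity type $(k,0)$ and modulus $\fc$ prime to $\fp$. Assume that $p$ splits or that $k\le p$. Let $\fm\ne\cO$ be a multiple of $\fc$ prime to $\fp$. For $(i,v)\in P_\fm$ represented by $\alpha$, put
\[
\lambda(i,v)=\alpha^k/\varphi(\alpha\fm L_i^{-1}).
\]
This is independent of $\alpha$ and lies in the number field generated over $K$ by the values of $\varphi$. It generates the ideal $(L_i\fm^{-1})^k$, so it is a unit. It also satisfies
\begin{equation}\label{eq:lambda}
\lambda(i,tv)=t^k\varphi((t))^{-1}\lambda(i,v).
\end{equation}

Let $\mathsf E_k(z,\Lambda)$ be the value at $s=0$ of $\sum_{\omega\in\Lambda}(z+\omega)^{-k}|z+\omega|^{-2s}$. Recall from \cite[II.3]{dS} that $\mathsf E_1$ differs from the Weierstrass $\zeta$-function by an $\mathbb R$-linear function, that $\mathsf E_2-\wp$ is constant, and that $(k-1)!\,\mathsf E_k=(-1)^k\wp^{(k-2)}$ for $k\ge3$.

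Every integral ideal prime to $\fm$ equals $\alpha\fm L_i^{-1}$ for one $i$ and for $w$ values of $\alpha$. So if $\chi$ is a character of $G_\fm$ and $\epsilon=\varphi\chi$, then
\begin{equation}\label{eq:Eis}
w\,\cL_\fm(\epsilon)=(k-1)!\sum_{(i,v)\in P_\fm}\chi([i,v])^{-1}\lambda(i,v)\,\mathsf E_k(\Omega_\infty v,\Omega_\infty L_i).
\end{equation}
Let $\partial=d/dz$, and let $a\ge3$ be any odd integer prime to $p\fm$. On $\cE_i$, define
\[
\cR_i=\partial^{k-1}(\partial\psi_a/\psi_a)=(-1)^{k-1}(k-1)!\,\big(a^k\mathsf E_k(az)-a^2\mathsf E_k(z)\big).
\]
Substituting $v\mapsto av$ and using \eqref{eq:lambda} and \eqref{eq:Eis}, we obtain
\begin{equation}\label{eq:smooth}
\sum_{(i,v)}\chi([i,v])^{-1}\lambda(i,v)\,\cR_i(\Omega_\infty v)
=(-1)^{k-1}w\,\big(\epsilon((a))-a^2\big)\,\cL_\fm(\epsilon).
\end{equation}

The derivation $\partial$ is integral, so $\cR_i$ has a reduction $R_i$. If $k\le p$, then $R_i$ satisfies Definition~\ref{def:ell}(i) with $e=k$, since $p\nmid(k-1)!$. If $k>p$, then $E_i$ is ordinary, and $\partial^p$ is a non-zero multiple of $\partial$ on $E_i$. In that case the condition holds with the $e\in[2,p]$ congruent to $k$ modulo $p-1$.

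The product $\lambda(i,v)\cR_i(\Omega_\infty v)$ is integral and $\mu_K$-invariant. Its reduction is therefore an elliptic function $\Theta$ on $G_\fm$. It is defined over $\FF_Q$ for some $Q$ independent of $\fm$ and $a$. The left side of \eqref{eq:smooth} reduces to $\Gamma_\Theta(\widetilde\chi)$ times a divisor of $w$. Hence
\begin{equation}\label{eq:le}
\Gamma_\Theta(\widetilde\chi)\neq0\ \Longrightarrow\ \ord_p\cL_\fm(\varphi\chi)\le0.
\end{equation}

\emph{The case $j=0$.}
Take $\varphi=\Psi$, and let $\fc$ be its conductor. The factors $1-\epsilon^{-1}(\mathfrak l)$ at primes $\mathfrak l\mid\fm$ are integral. By \eqref{eq:le}, it suffices to show that $\Lalg(\overline\epsilon)$ is integral, where $\epsilon=\Psi\chi$.

The conductor $\fm_0$ of $\epsilon$ is non-trivial because $\ff\nmid\fc$. Apply the formulas above with $(\epsilon,1,\fm_0)$ in place of $(\varphi,\chi,\fm)$.
\begin{itemize}
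\item For $k\ge3$, integrality follows from \eqref{eq:Eis}.
\item For $k=2$, the character $t\mapsto t^2\epsilon((t))^{-1}$ of $(\cO/\fm_0)^\times$ is non-trivial. So $\sum_v\lambda(i,v)=0$ by \eqref{eq:lambda}, and we may replace $\mathsf E_2$ by $\wp$ in \eqref{eq:Eis}.
\item For $k=1$, use \eqref{eq:smooth} with an odd $a$ such that $a\equiv1\bmod\fm_0$ and $a\equiv2\bmod p$. Then $\epsilon((a))-a^2=a-a^2$ is a unit.
\end{itemize}

\emph{The case $j<0$.}
Now $p\cO=\fp\fp^*$ and $k\ge2$. We use Katz's measure in the following form \cite[Theorem II.4.14]{dS}. For $\fg$ prime to $p$, there is an $\cO_{\CC_p}$-valued measure $\mu_\fg$ on $\Gal(\sR(\fg p^\infty)/K)$ such that
\begin{equation}\label{eq:Katz}
\int\epsilon\,d\mu_\fg=(\text{unit})\cdot\Big(1-\frac{\epsilon(\fp)}p\Big)\cL_{\fg\fp^*}(\epsilon).
\end{equation}
This holds for every $\epsilon$ of infinity type $(k_1,j_1)$ with $0\le-j_1<k_1$ and conductor dividing $\fg{\fp^*}^\infty$, viewed on the left as a $p$-adic Galois character.

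For $\epsilon=\Psi\chi$ we have $\ord_p\epsilon(\fp)=k\ge2$ and $\ord_p\epsilon^{-1}(\fp^*)=-j>0$. So the factors at $\fp$ and $\fp^*$ in \eqref{eq:Katz} are units. Taking $\fg$ to be the conductor of $\Psi\chi$ shows that $\Lalg(\overline{\Psi\chi})$ is integral.

Let $\fc$ be $\fp^*$ times the conductor of $\Psi$. Choose $k'\ge3$ with $k'\equiv k\bmod(p-1)$. Since $\mu_K$ injects into $(\cO/\fp^*)^\times$, there is a character $\varphi_1$ of infinity type $(k',0)$ and modulus $\fp^*$. For $\alpha\equiv1\bmod^*\fc$ prime to $\fp$,
\[
(\Psi/\varphi_1)((\alpha))=\alpha^{k-k'}\overline\alpha^{\,j}\equiv1\pmod\fP.
\]
So the reduction of $\Psi/\varphi_1$ is a character of $G_\fc$. Multiply $\varphi_1$ by its Teichm\"uller lift. We obtain $\varphi$ of infinity type $(k',0)$ and modulus $\fc$, congruent to $\Psi$ on ideals prime to $p\fc$. Let $\Theta$ be attached to $\varphi$.

Suppose that $\Gamma_\Theta(\widetilde\chi)\ne0$. Then $\cL_\fm(\varphi\chi)$ is a unit, by \eqref{eq:le} and \eqref{eq:Eis}. Write $\fm=\fg\fp^*$. By \eqref{eq:Katz}, $\int\varphi\chi\,d\mu_\fg$ is a unit. The congruent integral $\int\Psi\chi\,d\mu_\fg$ is then a unit too. It is an integral multiple of the integral number $\Lalg(\overline{\Psi\chi})$, which must therefore be a unit.
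\end{proof}

\subsection{Gamma transforms and class groups}

We use K.~Rubin's theorem on the Gras conjecture (\cite[Theorem 3.3]{Ru1}, \cite[Theorem 1]{Ru2}; see also \cite{OV}). Let $F/K$ be abelian with $p\nmid w[F:K]$, and let $C_F$ be its group of elliptic units. For every non-trivial irreducible $\ZZ_p$-representation of $\Gal(F/K)$, the corresponding components of $\mathrm{Cl}(F)\otimes\ZZ_p$ and $(\cO_F^\times/C_F)\otimes\ZZ_p$ have the same order.

\begin{Prop}\label{prop:A}
Let $\ff\ne\cO$ be prime to $p$, and let $a\nmid6pN\ff$ be a prime. There is an elliptic function $\Theta$ of type $(\cO,a,N\fp-1)$ on $G_\ff$ such that every character $\chi$ of $G_\ff$ with $\widetilde\chi\ne1$ satisfies
\[
\Gamma_\Theta(\widetilde\chi)\ne0\ \Longrightarrow\ A(\chi)=0 .
\]
It is defined over $\FF_Q$ for some $Q$ depending only on $K$ and $p$.
\end{Prop}

\begin{proof}
The function $\theta=\Delta^{a^2-1}\psi_a^{-12}$ on an elliptic curve is independent of the Weierstrass model and compatible with base change. Put $u([i,v])=\theta(v,L_i)$. By \cite[II.2.3--2.4]{dS}, $u(x)$ lies in $\sR(\ff)$ and is a unit away from $\ff$, and the Artin symbol of $x'$ sends $u(x)$ to $u(x'x)$. Since $\sR(\ff)$ is unramified above $p$, we may define
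\[
\Theta(x)=p^{-1}\log_pu(\fp x)\bmod\fP .
\]

To see that $\Theta$ is elliptic, we use the familiar Frobenius quotient from the theory of Coleman power series. Write $N=N\fp$, and let
\[
\phi:\cE_i\to\cE_i'=\cE_i/\cE_i[\fp]
\]
be the quotient map. Its reduction is purely inseparable of degree $N$, so it is the $N$-power Frobenius up to isomorphism. Its derivative at the origin has valuation one. Indeed, $\phi$ is multiplication by $p$ when $p$ is inert, and its dual is \'etale when $p$ splits.

Let $\theta'$ be the function attached to $\cE_i'$. Then $\theta'\circ\phi\equiv\theta^N\bmod p$. As $p$ is a uniformizer of $W$, the function
\[
\cR_i=\frac1p\left(\frac{\theta'\circ\phi}{\theta^N}-1\right)
\]
is regular at every point of the special fibre outside $E_i[a]$. Let $R_i$ be its reduction. For $x=[i,v]$ we have $1+p\cR_i(\Omega_\infty v)=u(\fp x)/u(x)^N$. Taking logarithms gives $R_i(\widetilde v)=\Theta(x)$.

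Next let $P\in\cE_i[a]$, defined over an unramified extension $W'$ of $W$. Choose formal parameters $t$ at $P$ and $t'$ at $\phi(P)$. Up to unit power series, $\theta$ and $\theta'$ equal $t^n$ and $t'^{\,n}$, where $n=-12$ if $P\ne0$ and $n=12(a^2-1)$ if $P=0$. By Weierstrass preparation, $t'\circ\phi$ is a unit times $t^N+pg(t)$, where $g(0)=0$ and $g'(0)$ is a unit. Thus
\[
(\theta'\circ\phi)/\theta^N=\big(1+pg(t)t^{-N}\big)^nV(t),\qquad V\in W'[[t]]^\times.
\]
The left side reduces to $1$, so $V\equiv1\bmod p$. The polar part of $R_i$ is therefore that of $n\,g(t)t^{-N}$ modulo $p$. It has order at most $N-1$, with equality for $P\neq0$. So $\Theta$ is elliptic, with $\lambda=1$, and each $R_i$ is defined over $W/pW$.

Now let $F$ be the field cut out by $\widetilde\chi$, and choose $\delta_0\in\Gal(F/K)$ with $\widetilde\chi(\delta_0)\ne1$. Then $\eta=N_{\sR(\ff)/F}(u(\fp))^{\delta_0-1}$ lies in $C_F$. Consider the linear form on $\cO_F^\times\otimes\FF$ given by
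\[
\varepsilon\longmapsto\sum_{\delta\in\Gal(F/K)}\widetilde\chi(\delta)^{-1}\,p^{-1}\log_p(\delta\varepsilon).
\]
It factors through the projection to the $\widetilde\chi$-eigenspace, and it sends $\eta$ to $(\widetilde\chi(\delta_0)-1)\Gamma_\Theta(\widetilde\chi)$.

That eigenspace is a line, by Dirichlet's unit theorem and because $\mu_p\not\subset F$. If $\Gamma_\Theta(\widetilde\chi)\ne0$, it is spanned by the projection of $\eta$. The corresponding component of $(\cO_F^\times/C_F)\otimes\ZZ_p$ then vanishes, and Rubin's theorem gives $A(\chi)=0$.
\end{proof}

\subsection{Typical characters}

Let $\omega(n)$ and $\Omega(n)$ count the prime factors of $n$ without and with multiplicity. An integer is \emph{$y$-smooth} if all its prime factors are at most $y$.

\begin{Defi}\label{def:typ}
Let $\chi$ have conductor $\ff$ with $N\ff\ge3$. Put $\ell=\log N\ff$ and $y=(\log\ell)^5$. We call $\chi$ \emph{typical} if:
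\begin{enumerate}[(T1)]
\item $\Omega(|G_\ff|)\le(\log\ell)^4$, and the kernel of $\chi$ in $G_\ff$ has $y$-smooth order;
\item some prime $\fq$ of degree one divides $\ff$ exactly once, and its norm $q$ satisfies $\log q\ge\ell^{0.95}$ and $2^{\omega(q-1)}\le\ell^{0.8}$, while every $y$-smooth divisor of $q-1$ is at most $\ell^{0.1}$.
\end{enumerate}
Let $\mathcal T$ be the set of typical characters.
\end{Defi}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The set $\mathcal T$ has density one by Proposition~\ref{prop:density}. Let $\chi\in\mathcal T$ be unramified above $p$, with $\ell$ large. Implied constants depend on $K$, $p$, $\Psi$ and $m$.

Let $\Theta$ come from Proposition~\ref{prop:L} or Proposition~\ref{prop:A}; in the second case $\fc=\cO$. Put $\fm=\lcm(\fc,\ff)$. Take for $a$ the least prime not dividing $6pN\fm$, so that $a\ll\ell$. The prime $\fq$ of (T2) does not divide $\fc$, so $\fn=\fq$ is admissible. We apply Theorem~\ref{thm:Gamma} to $\kappa=\widetilde\chi$.

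A prime dividing $|H|$ divides $p$, $m$, $|\ker\chi|$, or the integer $|G_\fm|/|G_\ff|\le N\fc$. Thus $|H|$ is $y$-smooth. Both $|H|$ and $d$ divide $|G_\fm|$, and $\Omega(|G_\fm|)\ll(\log\ell)^4$. Hence
\[
\log D\ll(\log\ell)^4\log y\ll(\log\ell)^5.
\]
The order of $G_\fq$ divides $h(q-1)$. So (T2) gives $|H_\fq|\le h\ell^{0.1}$ and $2^{|\Sigma_\fq|}\le h\ell^{0.8}$. Therefore
\[
\rho\log(c_Kea^2D)\ll\ell^{0.9}(\log\ell)^5.
\]
This is less than $\ell^{0.95}\le\log q$ once $\ell$ is large.

We obtain $s\equiv1\bmod m$, prime to $pd$, with $\Gamma_\Theta(\widetilde\chi^s)\ne0$. The order of $\chi$ is $d$ times a power of $p$, so $\chi^s$ is a conjugate of $\chi$ over $\QQ(\mu_m)$. It has conductor $\ff$. Also $\widetilde\chi\ne1$, because $|H|<|G_\fm|$. Applying the two propositions to their respective characters $\chi^s$ completes the proof.
\end{proof}

\begin{rem}\label{rem:GRH}
Assume GRH and fix $\varepsilon>0$. Then for almost all split primes $\fq$, of norm $q$, there are $\gg q^{1-\varepsilon}$ characters $\chi$ of conductor $\fq$ with $\ord_p\Lalg(\overline{\Psi\chi})=0$.

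Indeed, take $\chi$ faithful on $(\cO/\fq)^\times/\mu_K$, so that $|\ker\chi|\le h$. For almost all $q$ we have $\omega(q-1)\le1.1\log\log q$ by a theorem of Erd\H os, and the $p$-part of $q-1$ is at most $\log\log q$. So Theorem~\ref{thm:Gamma} applies with $m=1$. By Lemma~\ref{lem:Frob}, the whole Frobenius orbit of the resulting character is good. Up to a constant, the size of that orbit is at least the order of $p$ modulo the prime-to-$p$ part of $q-1$. Under GRH, this order exceeds $q^{1-\varepsilon}$ for almost all $q$, by \cite[Theorem 2]{KP}.
\end{rem}

\section{Proof of Theorem~\ref{thmB}}

Put $\ff=\fq^n\fg$ and $N=2N\fg$. Implied constants depend on $K$, $p$, $q$ and $\Psi$, and we take $C$ large. Choose $\Theta$, $\fm$ and $a$ as in the proof of Theorem~\ref{thmA}. Now $a$ is the least prime not dividing $6pq\,N\fc\,N\fg$, so $a\ll N$. The ideal $\fn=\fq^{\lfloor n/2\rfloor}$ is admissible.

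Let $\kappa=\widetilde\chi$ have order $d$, and let $d_0$ be the prime-to-$q$ part of $d$. The local component of $\chi$ at $\fq$ has conductor $\fq^n$, so $q^{n-1}\mid d$. Since $|G_\fm|\ll q^nN$, we get
\[
|\ker\kappa|\ll N,\qquad d_0\ll N.
\]

We may assume that $Q\equiv1\bmod q$. Let $Q_1=Q^{f}$, where $f\le d_0$ is the order of $Q$ modulo $d_0$. Let $q^b$ be the exact power of $q$ dividing $Q_1-1$. Then $q^b\ll N$, and $Q_1$ topologically generates $1+q^b\ZZ_q$.

Take $m=d_0q^b$. Every $s\equiv1\bmod m$ is congruent modulo $d$ to a power of $Q_1$. By Lemma~\ref{lem:Frob}, the conclusion of Theorem~\ref{thm:Gamma} therefore implies that $\Gamma_\Theta(\kappa)\neq0$.

It remains to check the hypothesis of that theorem. The set $\Sigma$ is empty, and
\[
D=|H|\le m\,|\ker\kappa|\ll N^3.
\]
In particular $|H|\le q^{\lfloor n/2\rfloor}$. Since $q\nmid w$, the cyclic group $U=(1+\fq)/(1+\fq^n)$ embeds in $G_{\fq^n}$, with index at most $h(q-1)$. The image of $H$ in $G_{\fq^n}$ meets $U$ in a subgroup of order at most $q^{\lfloor n/2\rfloor}$. That subgroup lies in $(1+\fn)/(1+\fq^n)$, so it maps trivially to $G_\fn$. Thus $\rho\le h(q-1)$.

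It now suffices to have
\[
q^{\lfloor n/2\rfloor}>(C_1N^5)^{h(q-1)}
\]
for a certain constant $C_1$. This holds when $n\ge C\log N$. So $\Gamma_\Theta(\widetilde\chi)\neq0$ for both choices of $\Theta$, and Propositions~\ref{prop:L} and~\ref{prop:A} give the theorem. \qed

\appendix
\section{The density of typical characters}\label{S:app}

\begin{Prop}\label{prop:density}
The set $\mathcal T$ of Definition~\ref{def:typ} has density one.
\end{Prop}

\begin{proof}
In this proof $\phi$ is Euler's function, on integers or ideals. We have $|G_\ff|=h\phi(\ff)/w$ for all but finitely many $\ff$. So there are $\frac hw(\mu*\phi)(\ff)+O(1)$ characters of conductor $\ff$. The Dirichlet series of $\mu*\phi$ is $\zeta_K(s-1)/\zeta_K(s)^2$. Hence there are $\asymp X^2$ characters with $N\ff\le X$. Removing the Euler factors above $p$ gives the same order of magnitude for $\ff$ prime to $p$.

Since $|G_\ff|\le hX$, we may discard any set of $o(X)$ conductors. Assume that $\sqrt X<N\ff\le X$, and put $\lambda=\log\log X$. Then $\lambda-1\le\log\ell\le\lambda$.

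We use two estimates. The number of $\ff$ divisible by a given ideal $\fa$ is $\ll X/N\fa$. By the Brun--Titchmarsh inequality, uniformly in $n$,
\begin{equation}\label{eq:BT}
\sum_{\substack{q\le X\text{ prime}\\ q\equiv1\ (n)}}\frac1q\ll\frac{\lambda}{\phi(n)}.
\end{equation}

Write $\ff=\ff_1\ff_2$, where $\ff_1$ is the product of the degree-one primes dividing $\ff$ exactly once. The sum of $1/N\ff_2$ over all possible $\ff_2$ converges, so we may assume that $N\ff_2\le\lambda$. Note that $|G_\ff|$ divides $h\phi(\ff_2)\prod_{\fq\mid\ff_1}(N\fq-1)$.

\emph{Condition (T1).}
Summing \eqref{eq:BT} over prime powers gives
\[
\sum_{\ff}\sum_{\fq\mid\ff_1}\Omega(N\fq-1)\ll X\sum_{r^b\le X}\frac{\lambda}{\phi(r^b)}\ll X\lambda^2.
\]
So we may assume that $\Omega(|G_\ff|)\le\lambda^3$.

Suppose that $r^2$ divides $|G_\ff|$ for a prime $r>\lambda^4$. Then $\ff_1$ has a prime factor of norm $\equiv1\bmod r^2$, or two prime factors of norm $\equiv1\bmod r$. By \eqref{eq:BT}, the number of such $\ff$ is
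\[
\ll X\sum_{r>\lambda^4}\lambda^2/r^2=o(X),
\]
and we discard them.

For a remaining $\ff$, a prime $r>\lambda^4$ dividing $|G_\ff|$ divides it exactly once. It divides $|\ker\chi|$ for a proportion $1/r$ of the characters of $G_\ff$. So the proportion for which $|\ker\chi|$ is not $\lambda^4$-smooth is at most $\lambda^3/\lambda^4$. Thus (T1) fails for only $o(X^2)$ characters.

\emph{Condition (T2).}
Put $Z=\exp((\log X)^{0.95})$. Then
\[
\sum_\ff\ \sum_{\fq\mid\ff_1,\ N\fq\le Z}\log N\fq\ll X\log Z=o(X\log X).
\]
Since $\log N\ff_1\gg\log X$, all but $o(X)$ of the $\ff$ have a prime $\fq\mid\ff_1$ with $N\fq>Z$. It suffices to show that the primes $q\le X$ failing either of the other two requirements satisfy $\sum1/q=o(1)$.

Expanding $1.1^{\omega(q-1)}$ as a divisor sum and applying \eqref{eq:BT} gives
\[
\sum_{q\le X}\frac{1.1^{\omega(q-1)}}q\ll\lambda\sum_{n\le X}\frac{\mu^2(n)\,0.1^{\omega(n)}}{\phi(n)}\ll\lambda(\log X)^{0.1}.
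\]
Since $1.1\log1.1>0.1$, the primes with $\omega(q-1)>1.1\lambda$ have $\sum1/q=o(1)$. The others satisfy $2^{\omega(q-1)}\le\ell^{0.8}$ for large $X$, because $1.1\log2<0.8$.

Finally, put $Y=\lambda^5\ge y$, $T=(\log X)^{0.05}$ and $\beta=1/\log Y$. By \eqref{eq:BT} and Rankin's trick, the primes for which $q-1$ has a $Y$-smooth divisor exceeding $T$ satisfy
\[
\sum\frac1q\ll\lambda\,T^{-\beta}\sum_{n\ Y\text{-smooth}}\frac{n^\beta}{\phi(n)}
\ll\lambda\exp\Big(-\frac{\lambda}{100\log\lambda}\Big)(\log Y)^{O(1)}=o(1).
\]
As $T\le\ell^{0.1}$ for large $X$, this completes the proof.
\end{proof}

\end{document}
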